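\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\RD}{\R_{\mathrm{Dul}}}
\newcommand{\Rae}{\R_{\mathrm{an},\exp}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill\rule{1.2mm}{3mm}\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{df}{Definition}[section]

\begin{document}

\title{A characterization of semisimple local systems\\
by o-minimal pluri-harmonic metrics}
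\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Mochizuki, the semisimple local systems on a smooth quasi projective variety are those which carry a tame pure imaginary pluri-harmonic metric. We prove that, near infinity, this metric is a quotient of convergent series in real powers and logarithms, and that it is definable in an o-minimal structure. No condition is imposed on the dimension or on the local monodromy, and the energy may be infinite. The same holds for every tame harmonic bundle. The structure $\Rae$, which suffices for period maps, does not suffice here, even in rank two on the projective line minus three points.
\end{abstract}

\section{Introduction}

\subsection{Main result}

\subsubsection{Main theorem}

Consider a flat bundle $(E,\nabla)$ on $X-D$, where $D$ is a normal crossing divisor in a smooth complex projective variety $X$. Refining work of Corlette \cite{C} and Jost--Zuo \cite{JZ}, Mochizuki \cite[Theorem 1.1]{M1} proved that semisimplicity of $(E,\nabla)$ is equivalent to the existence of a tame pure imaginary pluri-harmonic metric $h$, and that $h$ is unique up to a constant in the simple case. There, tameness is a condition on the eigenvalues of the Higgs field. We show that the metric itself is tame in the sense of o-minimal geometry.

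Near a point of $X$, take coordinates with $D\subset\{z_1\cdots z_n=0\}$, and write $z_j=\exp(\ii x_j-y_j)$. Let $H(x,y)$ be the matrix of $h$ in a flat frame, on the region
\[
 \Sigma_R=[-7,7]^n\times[R,\infty[^n .
\]
This region covers a punctured polydisc. A \emph{Dulac function} is the sum of a series of terms $c(x)\,y^{\mu}e^{-\gamma\cdot y}$, with real exponents $\gamma$, which converges geometrically once the terms are collected into finite groups. The precise conditions are in Definition \ref{df;dulac}. Let $\RD$ be the expansion of the real field by the real parts of all Dulac functions, each restricted to a region $\Sigma_R$ with $R$ large. It contains $\Rae$.

\begin{thm}\label{thm;main}
The structure $\RD$ is o-minimal. The flat bundle $(E,\nabla)$ is semisimple if and only if it has a tame pure imaginary pluri-harmonic metric with the following properties at every point of $X$, for large $R$.
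\begin{itemize}
\item $H=F/\tau$ on $\Sigma_R$, where $F$ is a matrix of Dulac functions and $\tau\not\equiv0$ is a Dulac function.
\item $H$ is definable in $\RD$ on $\Sigma_R$.
\end{itemize}
For simple $(E,\nabla)$, two such metrics are proportional.
\end{thm}

The two properties are local, and they do not depend on the residues being pure imaginary.

\begin{thm}\label{thm;local}
Every tame harmonic bundle on $(\Delta^{\ast})^n$ has the two properties of Theorem {\rm\ref{thm;main}} at the origin.
\end{thm}

Hodge theory suggests that $\Rae$ should be enough. It is not.

\begin{thm}\label{thm;example}
There is a simple local system of rank two on $\mathbb{P}^1-\{0,1,\infty\}$ whose tame pure imaginary harmonic metric is not definable in $\Rae$.
\end{thm}

\subsubsection{Some remarks}

We quote existence, uniqueness and the `if' part from \cite{M1}. What we add is the expansion, the definability and Theorem \ref{thm;example}. The existence theorem has since been extended to filtered flat bundles \cite{M3}, to irregular connections \cite{M4} and to other targets \cite{DM}. The behaviour of the metric at infinity is described by the norm estimates and the limit mixed twistor structures of Simpson \cite{Si} and Mochizuki \cite{M2}. The norm estimates determine $H$ up to bounded factors, which does not exclude oscillation.

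The closest precedent is the case of a polarized variation of Hodge structure. There Schmid's nilpotent orbit theorem \cite{Sch} gives a convergent expansion, and Bakker--Klingler--Tsimerman \cite{BKT} deduced definability in $\Rae$. See \cite{BM,EK} for definable structures on flat bundles. In the Hodge case the eigenvalues of the local monodromy have modulus one. Our concern is mainly the remaining case, where the residues of the Higgs field are not nilpotent. Then the exponents $\gamma$ can span a $\mathbb{Q}$-vector space of infinite dimension, and small divisors can occur among them.

We recover $h$ from the associated family of flat connections by a factorization in the spectral parameter. This is the loop group method of Dorfmeister--Pedit--Wu \cite{DPW}. It was related to Hodge theory by Daniel \cite{Da}, and applied to ends of surfaces by Kilian--Rossman--Schmitt \cite{KRSch}. We absorb the small divisors into divided differences, in the manner of the compensators of \'Ecalle and Roussarie.

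Dulac functions are a several variable relative of Ilyashenko's almost regular germs \cite{I}. Kaiser--Rolin--Speissegger \cite{KRS} proved o-minimality for a class of this kind without logarithms. Logarithms do occur here, so we prove the o-minimality that we need; compare \cite[Question 33]{H16}. The proof uses Ilyashenko's Phragm\'en--Lindel\"of argument, iterated asymptotic expansions as in Speissegger \cite{Sp}, and the criterion of Wilkie \cite{W} and Lion \cite{L}.

We treat one harmonic bundle at a time, and claim nothing about the dependence on the local system.

\subsection{The outline of the paper}

Section \ref{sec;pre} introduces Dulac series and recalls what we use from \cite{M2}. In Section \ref{sec;proj} we estimate the spectral projectors of the local monodromy, whose poles accumulate at $\lambda=0$. In Section \ref{sec;exp} we factorize the flat frames and obtain $H=F/\tau$. Section \ref{sec;omin}, which does not depend on Sections \ref{sec;proj} and \ref{sec;exp}, shows that $\RD$ is o-minimal. The three theorems are proved in Section \ref{sec;end}, and Section \ref{sec;app} gives some finiteness consequences.

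\section{Preliminary}\label{sec;pre}

\subsection{Notation}

We put $w_j=\ii x_j-y_j$, so that $z_j=e^{w_j}$. The rank of $E$ is $r$. The disc $\{|z|<c\}$ is denoted by $\Delta(c)$. The Banach algebra of bounded holomorphic functions on $O$ is $H^{\infty}(O)$. We write $f\asymp g$ when $f=O(g)$ and $g=O(f)$.

\subsection{Dulac series}

An \emph{exponential polynomial} is a finite sum $\sum c_{\gamma,\mu}(x)y^{\mu}e^{-\gamma\cdot y}$, where $\gamma\in\R^n$, $\mu\in\Z_{\geq0}^n$, and $c_{\gamma,\mu}$ is bounded and holomorphic on $\Delta(10)^n$. The coefficients may take values in a Banach space.

\begin{df}\label{df;dulac}
A Dulac series is a family $(F_k)$, $k\in\Z_{\geq0}^n$, of exponential polynomials for which there are positive constants $\sigma_j,M,C_0,C$ and a closed discrete set $\Lambda\subset[0,\infty[$ such that:
\begin{itemize}
\item every term of $F_k$ satisfies $\gamma_j\in\Lambda$, $\sigma_jk_j\leq\gamma_j\leq Mk_j$ and $\mu_j\leq Mk_j$;
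\item for all complex $y$ with $\Re y_j\geq0$,
\begin{equation}\label{eq;dulac}
 \|F_k(x,y)\|\leq C_0\prod_j\Bigl(C(1+|y_j|)^Me^{-\sigma_j\Re y_j}\Bigr)^{k_j}.
\end{equation}
\end{itemize}
The sum $\sum_kF_k$ is called a Dulac function.
\end{df}

The sum is bounded and holomorphic on a domain $\Re y_j>C'\log(2+|y_j|)$. When we restrict it to $\Sigma_R$, we take $R$ so large that the factors in brackets in (\ref{eq;dulac}) are at most $1/2$ for $y_j\geq R$.

A convergent power series $\sum a_kz^k$ is a Dulac series with $\sigma_j=1$. Dulac series are stable under sums, Cauchy products and complex conjugation. They are also stable under inversion when $F_0=1$. To see this, replace $\Lambda$ by the semigroup it generates and use majorant series. These operations preserve the $\sigma_j$.

Any exponential polynomial becomes a Dulac function after multiplication by $e^{-N\sum y_j}$ with $N$ large. In particular $\RD$ defines $\exp$ and the restricted analytic functions. Translating $y$ by a real vector preserves the class of Dulac functions, so we may rescale the $z_j$.

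\subsection{The family of flat connections}

Let $(E,\delbar_E,\theta,h)$ be a tame harmonic bundle on a punctured polydisc. For $\lambda\in\C^{\ast}$ the connection
\[
 \nabla^{\lambda}=\del_E+\delbar_E+\lambda^{-1}\theta+\lambda\theta^{\dagger}
\]
is flat, and $\nabla^1=\nabla$. We use the prolongation of this family near $\lambda=0$.

\begin{prop}[{\cite[Sections 8.7 and 8.8]{M2}}]\label{prop;moch}
After rescaling the coordinates, there is a frame $v$ of $E$ on $(\Delta(2)-\{0\})^n$, depending holomorphically on $\lambda\in\Delta(\delta_0)$, such that
\[
 \nabla^{\lambda}v=v\cdot\lambda^{-1}\sum_jA_j(z,\lambda)\,dw_j
\]
with $A_j$ holomorphic on $\Delta(2)^n\times\Delta(\delta_0)$. The eigenvalues of $R_j(\lambda):=A_j(0,\lambda)$ are $\alpha-a\lambda-\bar\alpha\lambda^2$, where $(a,\alpha)$ runs through a list $\mathcal{K}_j$ of $r$ elements of $\R\times\C$. Any two members of $\mathcal{K}_j$ satisfy $|a-a'|<1$. The $\alpha$ are the eigenvalues of the $j$-th residue of $\theta$.
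\end{prop}

The rescaling in this proposition only shrinks the polydisc, and we use the rescaled coordinates from now on.

\section{The spectral projectors of the local monodromy}\label{sec;proj}

\subsection{Resonances}

The eigenvalues of the $j$-th local monodromy of $\nabla^{\lambda}$ are
\begin{equation}\label{eq;eigen}
 e_{a,\alpha}(\lambda)=\exp\bigl(-2\pi\ii(\alpha/\lambda-a-\bar\alpha\lambda)\bigr),
 \qquad
 \log|e_{a,\alpha}(\lambda)|=2\pi(1+|\lambda|^2)\Im(\alpha/\lambda).
\end{equation}
This holds for small $\lambda$ by Proposition \ref{prop;moch}, and on $\C^{\ast}$ by analytic continuation. Let $S_j\subset\C^{\ast}$ be the set where $e_{a,\alpha}=e_{a',\alpha'}$ for two members of $\mathcal{K}_j$ with $\alpha\neq\alpha'$. Put $S=\bigcup S_j$. For such a pair, with $\beta=\alpha-\alpha'$, the solutions are
\begin{equation}\label{eq;res}
 \lambda=\beta/s,\qquad s\in\R,\qquad s-|\beta|^2/s\in a-a'+\Z .
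\end{equation}

Let $d_0>0$ be a lower bound for these $|\beta|$. Fix a small $\delta<\min(\delta_0,d_0/4,1/2)$ with the following properties.
\begin{itemize}
\item $|a\lambda+\bar\alpha\lambda^2|<d_0/4$ for $|\lambda|\leq\delta$.
\item The zeros of $e_{a,\alpha}-e_{a',\alpha'}$ $(\alpha\neq\alpha')$ in $0<|\lambda|\leq\delta$ are simple, and none lies on $|\lambda|=\delta$.
\item $\epsilon_0:=4\delta\max|\alpha|$ is smaller than $1-|a-a'|$ for any two members of any $\mathcal{K}_j$.
\end{itemize}
Put $B=\Delta(\delta)$ and $T_0=\{\delta_1<|\lambda|<\delta\}$, where $\delta_1$ is chosen so that $\overline{T_0}\cap S=\emptyset$.

We enclose $S\cap B$ in discs, using the coordinate $1/\lambda$. By (\ref{eq;res}), there is $p$ such that every disc of radius one contains at most $p$ of its points. Take a small $\eta>0$, and divide the points into the classes generated by the relation of being at distance at most $\eta$. Each class has at most $p$ points and spans a segment in a line through $0$. Lengthen the $\nu$-th segment at both ends by $\eta/8$, respectively $\eta/4$. Let $D_{\nu}\subset D'_{\nu}$ be the open discs with these diameters. The $D'_{\nu}$ are disjoint, have diameter less than one, and do not meet $T_0$. We regard them as subsets of $B$, and put
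\[
 T_{\nu}=D'_{\nu}-\overline{D_{\nu}},\qquad
 \Omega=B-\Bigl(\{0\}\cup\bigcup_{\nu\geq1}\overline{D_{\nu}}\Bigr).
\]
Let $p_{\nu}$ take a function on $T_{\nu}$ to the negative part of its Laurent series in the coordinate $1/\lambda$. The moduli of the annuli $T_{\nu}$ are bounded below. Hence the operators $p_{\nu}:H^{\infty}(T_{\nu})\to H^{\infty}(\Omega)$ are uniformly bounded.

\subsection{The estimate of the projectors}

The $R_j$ commute. Let $\pi_{j,\alpha}(\lambda)$ be the spectral projector of $R_j$ for the eigenvalues near $\alpha$. It is holomorphic on $\overline{B}$. For $\lambda\in\overline{B}-(S\cup\{0\})$, no two eigenvalues of $R_j/\lambda$ differ by a nonzero integer. By the classical theory of regular singularities, there is a unique invertible $P(z,\lambda)$, holomorphic in $z\in\Delta(2)^n$ and in such $\lambda$, with $P(0,\lambda)=1$, for which
\[
 v\,P\exp\Bigl(-\sum w_jR_j/\lambda\Bigr)
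\]
is flat. We put
\[
 \Pi_{j,\alpha}=P\,\pi_{j,\alpha}\,P^{-1}=\sum_k\Pi_{j,\alpha,k}(\lambda)\,z^k .
\]

\begin{lem}\label{lem;proj}\mbox{}
\begin{enumerate}
\item $\Pi_{j,\alpha,k}$ is meromorphic on $B$. Its poles have order at most $r^2$, and they lie in $\{\lambda\in S_j\mid k_j|\lambda|\geq\delta\}$.
\item Let $|\lambda_0|=1$. The sum of the $\Pi_{j,\alpha}$ over all $\alpha$ with a given value of $\Im(\bar\alpha\lambda_0)$ has no pole on $\R\lambda_0$.
\item $|\Pi_{j,\alpha,k}|\leq C^{1+|k|}$ on $\Omega$.
\end{enumerate}
\end{lem}
\pf
Let $M(z,\lambda)$ be the $j$-th monodromy at $z$, written in the frame $v$. On the torus $|z_1|=\cdots=|z_n|=1$ it is holomorphic in $\lambda\neq0$, and it is $O(e^{C/|\lambda|})$ by Gronwall's inequality. The matrix $\Pi=\Pi_{j,\alpha}$ is its spectral projector for the eigenvalues $e_{a,\alpha}$ with the given $\alpha$. Thus $\Pi$ is a polynomial in $M$ and its eigenvalues, divided by the resultant $\prod(e_{a,\alpha}-e_{a',\alpha'})$, where $\alpha'\neq\alpha$.

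By Cauchy's formula, the poles of $\Pi_{j,\alpha,k}$ in $B-\{0\}$ lie in $S_j$ and have order at most $r^2$. The second assertion follows away from $0$, because on $\R\lambda_0$ the groups are separated by the moduli in (\ref{eq;eigen}). On $\Omega$ the ratios $e_{a,\alpha}/e_{a',\alpha'}$ stay away from $1$. Therefore
\begin{equation}\label{eq;crude}
 |\Pi_{j,\alpha,k}(\lambda)|\leq e^{C/|\lambda|}\qquad(\lambda\in\Omega).
\end{equation}

Now expand in $z_j$ alone: $\Pi=\sum\Pi_mz_j^m$ and $A_j=\sum A_{j,m}z_j^m$. For generic $\lambda$, the matrix $P_{|z_j=0}$ conjugates $R_j$ to $A_{j,0}$. So $\Pi_0$ is the spectral projector of $A_{j,0}$ for the eigenvalues near $\alpha$, and it is holomorphic on $B$. Idempotency and flatness of $\Pi$ give
\[
 \Pi_0\Pi_m\Pi_0-(1-\Pi_0)\Pi_m(1-\Pi_0)=-\sum_{0<l<m}\Pi_l\Pi_{m-l},
 \qquad
 (\lambda m+\operatorname{ad}A_{j,0})\Pi_m=-\sum_{0<l\leq m}[A_{j,l},\Pi_{m-l}].
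\]
The first equation determines the diagonal blocks of $\Pi_m$. On the off-diagonal blocks, $\operatorname{ad}A_{j,0}$ has eigenvalues of modulus at least $d_0/2$. So the second equation determines these blocks when $m|\lambda|<\delta$. By induction, $\Pi_m$ is holomorphic on $B\cap\{m|\lambda|<\delta\}$. This completes the first two assertions.

Put $m=\max(k_j,1)$. For $|\lambda|\geq\delta/(3m)$, the third assertion follows from (\ref{eq;crude}). For smaller $\lambda$, apply the maximum principle inside the circle $|\lambda|=\delta/(2m)$, modified by detours along the circles $\del D'_{\nu}$ which it meets.
\qed

\section{The expansion of the metric}\label{sec;exp}

\subsection{Factorization near $\lambda=0$}

We put
\[
 \varphi_j=2\lambda y_j\sum_{\alpha}\bar\alpha\,\pi_{j,\alpha},\qquad
 K_j=R_j/\lambda-\sum_{\alpha}(\alpha/\lambda-\bar\alpha\lambda)\pi_{j,\alpha}.
\]
The eigenvalues of $K_j$ are the real constants $-a$. All these matrices commute, and
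\begin{equation}\label{eq;split}
 w_jR_j/\lambda=\varphi_j+w_jK_j+\sum_{\alpha}(\alpha w_j/\lambda+\bar\alpha\lambda\bar w_j)\pi_{j,\alpha}.
\end{equation}

A \emph{family} will mean any collection of matrices $F_k(x,y,\lambda)$, $k\in\Z^n_{\geq0}$. Families are multiplied by the Cauchy product. Factors such as $e^{-\varphi_j}$ and $e^{-w_jK_j}$ are placed in degree $0$. A family is \emph{regular} on $O\subset B$ if every $F_k$ is holomorphic in $\lambda\in O$. It is a \emph{unit} on $O$ if moreover $F_0$ is everywhere invertible. The first two assertions of Lemma \ref{lem;proj} are preserved under conjugation by a unit on $B$.

\subsubsection{The factors $e^{-\varphi_j}$}

\begin{prop}\label{prop;A}
There is a Dulac series $W$ of matrices over $H^{\infty}(\Omega)$, with $W_0=1$ and $\sigma_j=1-\epsilon_0$, such that $V=Pe^{-\sum\varphi_j}P^{-1}W$ is a unit on $B$.
\end{prop}
\pf
Suppose that $W$ and $V$ have been found for $\varphi_1+\cdots+\varphi_{j-1}$, and that for $i\geq j$ the term $W_k$ depends on $(x_i,y_i)$ only through the factor $z_i^{k_i}$. Put
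\[
 \Pi_{\alpha}=W^{-1}\Pi_{j,\alpha}W=V^{-1}\Pi_{j,\alpha}V,\qquad
 J=\sum_{\alpha}e^{-2\lambda\bar\alpha y_j}\Pi_{\alpha}.
\]
The first expression and the third assertion of Lemma \ref{lem;proj} show that $\Pi_{\alpha}$ is a Dulac series over $H^{\infty}(\Omega)$. The second expression shows that it satisfies the other two assertions. It is enough to find a Dulac series $W'$, of the same kind in the variables $i>j$, such that $JW'$ is a unit on $B$. We then continue with $WW'$ and $VJW'$.

\emph{The local problem.} Let $\R\lambda_0$, $|\lambda_0|=1$, be the line containing $S\cap D_{\nu}$. Put $b_{\alpha}=\bar\lambda_0\Re(\bar\alpha\lambda_0)$, so that $\lambda b_{\alpha}$ is real on this line. The difference $\bar\alpha-b_{\alpha}$ depends only on $\Im(\bar\alpha\lambda_0)$. By the second assertion of Lemma \ref{lem;proj}, $J$ is a unit on $D'_{\nu}$ times $\sum e^{-2\lambda b_{\alpha}y_j}\Pi_{\alpha}$.

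Let $m_{\nu}$ be the least integer with $m_{\nu}\sup_{D'_{\nu}}|\lambda|\geq\delta$. Only $O(m)$ indices $\nu$ satisfy $m_{\nu}\leq m$. Write $\Pi_{\alpha}=\Pi_{\alpha}^{<}+\Pi_{\alpha}^{\geq}$, according as $k_j<m_{\nu}$ or $k_j\geq m_{\nu}$. Then $\sum e^{2\lambda b_{\alpha}y_j}\Pi_{\alpha}^{<}$ is a unit on $D'_{\nu}$. Multiplying by it on the left, we see that $J$ is a unit on $D'_{\nu}$ times
\[
 N=1-\sum_{\alpha,\beta}e^{2\lambda(b_{\alpha}-b_{\beta})y_j}\,\Pi_{\alpha}^{\geq}\Pi_{\beta}.
\]
The poles of $N^{-1}$ have order at most $r^2$.

Let $\chi_{\alpha\beta}(y_j,\lambda)$ be the Hermite interpolation polynomial in $\lambda$ of $e^{2\lambda(b_{\alpha}-b_{\beta})y_j}$, at the points of $S_j\cap D_{\nu}$, each with multiplicity $3r^2$. Define $N_{\nu}$ by replacing the exponentials in $N$ with the $\chi_{\alpha\beta}$. Then $(N_{\nu}-N)N^{-1}$ is regular on $D'_{\nu}$ and has no term of degree $0$. Hence $J$ is a unit on $D'_{\nu}$ times $N_{\nu}$.

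Each $\chi_{\alpha\beta}$ is an exponential polynomial in $y_j$, of degree less than $3r^2$, with real exponents in $[-\epsilon_0,\epsilon_0]$. Write it in Newton's form. A divided difference is an average of a derivative over the convex hull of the nodes, and on this hull $2\lambda(b_{\alpha}-b_{\beta})$ is real. Therefore
\[
 |\chi_{\alpha\beta}|\leq C(1+|y_j|)^{3r^2p}\,e^{\epsilon_0\Re y_j}\qquad(\Re y_j\geq0,\ \lambda\in B),
\]
however close the nodes are to each other.

The $\chi_{\alpha\beta}$ multiply only terms with $k_j\geq m_{\nu}\geq1$. So $N_{\nu}$ is a Dulac series over $H^{\infty}(T_{\nu})$, with $\sigma_j=1-\epsilon_0$ and with constants independent of $\nu$. One set $\Lambda$ serves for all $\nu$, since only finitely many $\nu$ contribute for a given $k_j$.

\emph{The global problem.} Define an operator on matrices over $H^{\infty}(\Omega)$ by
\[
 \mathcal{N}f=\sum_{\nu}p_{\nu}\bigl((N_{\nu}-1)f\bigr).
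\]
In degree $k$ there are only $O(k_j)$ nonzero summands. Hence $\mathcal{N}$ is a Dulac series of bounded operators, with $\mathcal{N}_0=0$. Put $W'=(1+\mathcal{N})^{-1}1$.

From $W'=1-\mathcal{N}W'$ we see by induction on $|k|$ that $W'_k$ is rational in $\lambda$, with poles in $S_j\cap B$. Applying $p_{\nu}$ to the same equation gives $p_{\nu}(N_{\nu}W')=0$. So $JW'$ is regular on every $D'_{\nu}$, and hence on $B$. Its term of degree $0$ is $e^{-\varphi_j}$, which is invertible.
\qed

\subsubsection{The factors $e^{-w_jK_j}$}

\begin{prop}\label{prop;B}
We have $Pe^{-\sum(\varphi_j+w_jK_j)}=VUQ$, where:
\begin{itemize}
\item $V$ is as in Proposition {\rm\ref{prop;A}};
\item $Q$ is a Dulac series over $H^{\infty}(T_0)$ with $Q_0=1$;
\item $U^{\pm1}$ are finite sums of Dulac series over $H^{\infty}(T_0)$ multiplied by scalar exponential polynomials, and $\lambda^NU^{\pm1}$ are regular on $B$ for some $N$.
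\end{itemize}
\end{prop}
\pf
Without the $K_j$, this holds with $U=1$ and $Q=W^{-1}P$. Suppose that it holds with $K_1,\ldots,K_{j-1}$, and that $Q$ still has $\sigma_i=1-\epsilon_0$ for $i\geq j$. For a family $F$, let $F^{\circ}$ be its part with $k_j=0$. This operation is multiplicative.

Put $J=Qe^{-w_jK_j}Q^{-1}$. The matrix $e^{-w_jK_j}$ is a finite sum of functions $e^{aw_j}w_j^m$ multiplied by polynomials in $K_j$. So
\[
 (J^{\circ})^{-1}J-1=(J^{-1})^{\circ}(J-J^{\circ})
\]
is a finite sum of functions $e^{(a-a')w_j}w_j^m$ multiplied by Dulac series having only terms with $k_j\geq1$. It is therefore a Dulac series, with $\sigma_j=1-\epsilon_0-\max|a-a'|>0$ and the other $\sigma_i$ unchanged. We replace $U$ by $UJ^{\circ}$, and $Q$ by $(J^{\circ})^{-1}JQ$.

It remains to bound the poles of $(J^{\circ})^{\pm1}$. We have $QK_jQ^{-1}=(VU)^{-1}PK_jP^{-1}(VU)$, and
\[
 (PK_jP^{-1})^{\circ}=A_j^{\circ}/\lambda-\sum_{\alpha}(\alpha/\lambda-\bar\alpha\lambda)\Pi_{j,\alpha}^{\circ}.
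\]
By Lemma \ref{lem;proj}, this family has only a simple pole at $0$. Finally, $(J^{\circ})^{\pm1}$ are polynomials of degree less than $r$ in $(QK_jQ^{-1})^{\circ}$.
\qed

At a point of $\Sigma_R$ with $R$ large, all these families and their inverses are summable in $H^{\infty}(T_0)$. By the maximum principle, the sums of $V^{\pm1}$ and $\lambda^NU^{\pm1}$ are holomorphic on $B$. From now on the letters denote the sums.

\subsection{Recovering the metric}

\subsubsection{A boundary value problem}

Let $s(\lambda)$ be the $\nabla^{\lambda}$-flat frame on the universal covering which equals a fixed orthonormal basis at a base point. Put $\lambda'=-1/\bar\lambda$. For an invertible matrix function $A$, put $A^{\sharp}(\lambda)=(A(\lambda')^{\ast})^{-1}$, where $\ast$ is the conjugate transpose. We have $(A_1A_2)^{\sharp}=A_1^{\sharp}A_2^{\sharp}$.

At a given point, write $s=e\,\Psi(\lambda)$ with $e$ orthonormal. The metric is a flat pairing between $\nabla^{\lambda}$ and $\nabla^{\lambda'}$, so $\Psi^{\sharp}=\Psi$. The matrix of $h$ in the frame $s(1)$ is thus
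\begin{equation}\label{eq;H}
 H=\Psi(1)^{\ast}\Psi(1)=\Psi(-1)^{-1}\Psi(1).
\end{equation}

Let $M_j(\lambda)$ be the monodromy matrices of $s$. Let $\tilde\pi_{j,\alpha}$ be their spectral projectors, grouped according to $\alpha$. These are meromorphic on $\C^{\ast}$, with poles in $S$. Put
\[
 G=\exp\Bigl(-\sum_{j,\alpha}(\alpha w_j/\lambda+\bar\alpha\lambda\bar w_j)\tilde\pi_{j,\alpha}\Bigr).
\]
Since $M_j^{\sharp}=M_j$ and $e_{a,\alpha}^{\sharp}=e_{a,\alpha}$, we have $\tilde\pi_{j,\alpha}(\lambda')^{\ast}=\tilde\pi_{j,\alpha}(\lambda)$. It follows that $G^{\sharp}=G$.

Near $\overline{T_0}$ we can write $s=vPe^{-\sum w_jR_j/\lambda}\,Z(\lambda)$, where $Z$ is holomorphic, invertible and independent of the point. Then $\tilde\pi_{j,\alpha}=Z^{-1}\pi_{j,\alpha}Z$. By (\ref{eq;split}) and Proposition \ref{prop;B},
\begin{equation}\label{eq;Psi}
 \Psi=V_1\,UQZ\,G\ \text{ on }T_0,\qquad
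 \Psi=V_1^{\sharp}\,(UQZ)^{\sharp}\,G\ \text{ on }T_{\infty}.
\end{equation}
Here $V_1$ is holomorphic and invertible on $B$. We write $T_{\infty}$ and $B_{\infty}\subset\mathbb{P}^1$ for the images of $T_0$ and $B$ under $\lambda\mapsto\lambda'$.

Put $T=\{\delta_1<|\lambda|<1/\delta_1\}$. Take a polynomial $q(\lambda)$, with zeros in $S\cap T$, which clears the poles in $T$ of all products $\prod_j\tilde\pi_{j,\alpha_j}$. Consider the following conditions on $g\in q^{-1}H^{\infty}(T)^r$.
\begin{description}
\item[(I)] $UQZg$ extends holomorphically from $T_0$ to $B$.
\item[(II)] $(UQZ)^{\sharp}g$ extends holomorphically from $T_{\infty}$ to $B_{\infty}$.
\item[(III)] $f:=G^{-1}g$ is holomorphic on $T$.
\end{description}
By (\ref{eq;Psi}), they say exactly that $\Psi f$ extends to $\mathbb{P}^1$, that is, $\Psi f$ is constant. So the solutions form a space of dimension $r$, on which $g\mapsto f(1)$ is bijective. By (\ref{eq;H}),
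\begin{equation}\label{eq;fH}
 f(-1)=Hf(1).
\end{equation}

\subsubsection{Reduction to linear algebra}

\begin{prop}\label{prop;quot}
$H=F/\tau$ on $\Sigma_R$, where $F$ is a matrix of Dulac functions and $\tau\not\equiv0$ is a Dulac function.
\end{prop}
\pf
Let $\mathcal{R}$ be the ring generated by the scalar Dulac functions and exponential polynomials. Define $Lg$ as the pair formed by the negative Laurent part of $\lambda^NQZg$ on $T_0$ and the positive Laurent part of $\lambda^{-N}(QZ)^{\sharp}g$ on $T_{\infty}$. Conditions (I) and (II) imply $Lg=0$.

The operator $L$ is a Dulac series. Its constant term $L_0$ is obtained by setting $Q=1$. The kernel and the cokernel of $L_0$ are the \v Cech groups $H^0$ and $H^1$ of $\mathcal{F}(2N)$ for the covering $\{B,T,B_{\infty}\}$. Here $\mathcal{F}$ is the fixed vector bundle on $\mathbb{P}^1$ glued from $q$, $Z$ and $Z^{\sharp}$. Working with bounded functions makes no difference: near each boundary circle one of the two relevant components of a $0$-cochain is bounded, so a cochain with bounded coboundary is bounded.

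Increase $N$ so that $H^1=0$. Then $L_0$ has a bounded right inverse $L_0^{-1}$, and
\[
 \ker L=\bigl(1+L_0^{-1}(L-L_0)\bigr)^{-1}\ker L_0 .
\]
Thus, for $R$ large, $\ker L$ has a finite basis $g_1,\ldots,g_d$ of Dulac functions.

On $g=\sum\xi_ig_i$, conditions (I) and (II) amount to the vanishing of finitely many Laurent coefficients. These are linear equations in $\xi$ over $\mathcal{R}$.

Consider (III) at a zero $\lambda_1$ of $q$. The coefficient of $y_j$ in the exponent of $G^{-1}$ is $-(\alpha/\lambda+\bar\alpha\lambda)$. Its imaginary part at $\lambda_1$ is $-c_{\alpha}$, where $c_{\alpha}=(1-|\lambda_1|^2)\Im(\alpha/\lambda_1)$. By (\ref{eq;eigen}), the matrix
\[
 \exp\Bigl(\ii\sum_{j,\alpha}c_{\alpha}y_j\tilde\pi_{j,\alpha}\Bigr)
\]
is holomorphic and invertible near $\lambda_1$. After multiplication by it, the Laurent coefficients of $G^{-1}$ at $\lambda_1$ are exponential polynomials with real exponents. So (III) is also a finite linear system over $\mathcal{R}$. At $\lambda_1=\pm1$ we have $c_{\alpha}=0$, so $f(\pm1)$ is linear in $\xi$ over $\mathcal{R}$.

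The whole system has corank $r$ at every point. By Cramer's rule, it has $r$ solutions over $\mathcal{R}$ which form a basis outside the zero set of a nonzero element of $\mathcal{R}$. By (\ref{eq;fH}), the entries of $H$ are quotients of elements of $\mathcal{R}$. Multiply the numerators and a common denominator by a high power of $e^{-\sum y_j}$.
\qed

\section{O-minimality}\label{sec;omin}

We use the following criterion. Lion's theorem makes the finiteness hypothesis uniform in parameters, and Wilkie's theorem of the complement then applies.

\begin{prop}[\cite{L,W}]\label{prop;lion}
For each $n$, let $\mathfrak{F}_n$ be an algebra of real analytic functions on $\R^n$ containing the affine functions. Assume that these algebras are stable under partial derivatives, composition with affine maps, and inversion of nowhere vanishing functions. Assume that every map $\R^n\to\R^n$ with components in $\mathfrak{F}_n$ has finitely many nondegenerate zeros. Then the expansion of the real field by all these functions is o-minimal.
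\end{prop}

Given an infinite sequence of zeros, we shall find a connected family of zeros containing a subsequence. The parameter spaces of these families are called charts.

\subsection{Charts}

\subsubsection{Definition}

A chart $\cC$ of length $m$ has \emph{small coordinates} $u=(u_1,\ldots,u_q)$ and \emph{exponents} $Y_1,\ldots,Y_m$. We write $t_i=e^{-Y_i}$, and call $t^{\gamma}=e^{-\sum\gamma_iY_i}$, $\gamma_i\in\R$, a monomial. The exponents, the complex domains $\cB_i(R)$, and the rings $\cA_i$ of germs as $R\to\infty$ are defined inductively. A germ is \emph{normal} if it equals $c\,t^{\gamma}(1+o(1))$ with $c\in\R-\{0\}$. The symbols $o$ and $O$ are uniform on $\cB_i(R)$ as $R\to\infty$, unless we say otherwise.

We start with $Y_0=1$, $\cB_0(R)=\Delta(1/R)^q$, and the ring $\cA_0=\R\{u\}$ of convergent power series.
\begin{itemize}
\item $Y_i$ is either a new complex coordinate, in which case it is called \emph{free}, or a normal element of $\cA_{i-1}$ with $c>0$, in which case it is called \emph{dependent}.
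\item Take the set of points over $\cB_{i-1}(R)$ where $\Re Y_i>R\Re Y_{i-1}$. Then $\cB_i(R)$ is the union of those connected components which contain real points.
\item $\cA_i$ consists of the germs of holomorphic functions $f$ on some $\cB_i(R)$, real at real points, for which there are $f_{\nu}\in\cA_{i-1}$ and real numbers $\beta_1<\beta_2<\cdots\to\infty$ such that
\[
 f-\sum_{\beta_{\nu}\leq N}f_{\nu}\,t_i^{\beta_{\nu}}=O(t_i^N)\quad\text{for every }N.
\]
Each of these estimates is required on some $\cB_i(R_N)$.
\end{itemize}
We put $\cB(R)=\cB_m(R)$ and $\cA(\cC)=\cA_m$. Finally, a chart includes a \emph{marked sequence} of real points which lies eventually in each $\cB(R)$. We pass to subsequences freely.

Elements of $\cA_{i-1}$ are $O(t_i^{-\epsilon})$ for every $\epsilon>0$, so $\cA_i$ is a ring. An element of $\cA_m$ is \emph{flat} if it is $O(t_m^N)$ for every $N$.

\subsubsection{Quasi-analyticity}

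Recall the Phragm\'en--Lindel\"of principle: a bounded holomorphic function on a right half plane is zero if it decays faster than every exponential along the real axis.

\begin{lem}\label{lem;one}
Assume that $q=0$ and that $x=Y_1$ is the only free exponent. Then flat elements vanish. Moreover, $\cA_m$ is a field stable under $d/dx$, and its nonzero elements have the form $c\,t^{\gamma}(1+O(t_1^{\epsilon}))$.
\end{lem}
\pf
We use induction on $m$. The other assertions follow from the first. Indeed, a nonzero element then has a first nonzero coefficient. This gives its form, and gives its inverse by a geometric series. Expansions can be differentiated by Cauchy's estimate on discs of radius $|t_m|$, on which the $Y_j$ vary by $o(1)$.

The first assertion is clear for $m=1$. Let $m\geq2$, and let $\del$ be the derivative with respect to $\log Y_m$. On the real axis, $\cA_{m-1}$ and $x$ generate a Hardy field, so the quotients below have limits there. Let $l<m$ be the index with $\log Y_m\asymp Y_l$ on the real axis. By l'H\^opital's rule and the induction hypothesis, $\del x=O(1)$, and $\del Y_j=O(t_1^{\epsilon})$ for $j<l$.

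For $1\leq i<m$, put $b_i=\del\log(Y_m/Y_i)$. On the real axis $0<b_i<1$ and $b_1\to1$. Also, $b_i$ is not integrable with respect to $d\log Y_m$. For $i\geq2$ it is a normal element of $\cA_{m-1}$. Its monomial involves only $t_j$ with $j<l$, since otherwise $b_i=O(Y_m^{-\epsilon})$ on the real axis.

Fix a large $R$. Start from a large real $x^0$, and continue $x$ along the arc $Y_m=Y_m^0e^{\ii\vartheta}$, $|\vartheta|<\pi/2$. The superscript $0$ denotes initial values. As long as the path stays in $\cB_{m-1}(R)$, we have $x=x^0+O(1)$, and $Y_j=Y_j^0+o(1)$ for $j<l$, as $x^0\to\infty$. For $2\leq i<m$ it follows that $b_i=b_i^0(1+o(1))$, and so
\[
 \log Y_i=\log Y_i^0+\ii\vartheta\bigl(1-b_i^0(1+o(1))\bigr).
\]
We obtain
\[
 \Re Y_i\asymp Y_i^0\,\bigl(\pi/2-|\vartheta|+b_i^0\bigr),
\]
which also holds for $i=1$. Put $\rho_i=Y_i/Y_{i-1}$. Up to a constant, $\Re Y_{i-1}/\Re Y_i$ is then bounded by the initial value of
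\[
 \rho_i^{-1}b_{i-1}/b_i=\rho_i^{-1}-\del(\rho_i^{-1})/b_i .
\]
This tends to $0$, because $\del(\rho_i^{-1})$ is integrable and $b_i$ is not. So for large $x^0$ the path cannot leave $\cB_{m-1}(R)$.

Thus $x$ is a holomorphic function of $Y=Y_m$ on a half plane $\Re Y>r_0$. There $\psi(Y):=Y_{m-1}$ satisfies $\Re\psi>0$ and $|R\psi|<|Y|/4$. For $\Re w>r_0$, the map $Y\mapsto w+R\psi(Y)$ sends $\{\Re Y>r_0,\ |Y|<2|w|\}$ into a compact subset of itself. It has a unique fixed point $Y(w)$. This point is holomorphic in $w$, and it is real and larger than $w$ for real $w$. The corresponding $x$ lies in $\cB_m(R)$. A flat element therefore gives a bounded holomorphic function of $w$ to which the Phragm\'en--Lindel\"of principle applies.
\qed

\begin{lem}\label{lem;qa}
Let $\cC$ be any chart. For large $R$, the real points of $\cB(4R)$ lie in one connected component of the real part of $\cB(R)$. Flat elements of $\cA(\cC)$ vanish.
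\end{lem}
\pf
Let $m\geq1$. Note that $Y_1$ is free. We use $u$ and the ratios $\rho_i=Y_i/Y_{i-1}$, for free $i$, as real coordinates. For dependent $k$, let $k'$ be the preceding dependent index, or $0$ if there is none. The normal elements $Y_k$ and $Y_k/Y_{k'}$ tend to infinity along the marked sequence. So there is $\epsilon>0$ such that, at real points of $\cB_{k-1}(R)$ with $R$ large:
\begin{itemize}
\item $Y_k$ lies within a factor $2$ of its leading term $c\,t^{\gamma}$;
\item $Y_k\geq e^{\epsilon Y_j}$ if $t_j$ occurs in that term;
\item $Y_k/Y_{k'}\geq e^{\epsilon Y_1}$.
\end{itemize}
By the last inequality and induction on $k$, the convex set
\[
 \mathcal{P}=\{|u_a|<1/R,\quad R<\rho_i<2\rho_1\text{ for free }i\}
\]
is contained in $\cB(R)$.

Take a real point of $\cB(4R)$. Decrease the free ratios to $2R$, one at a time, beginning with the largest index. We check, by induction on $k$, that $Y_k>RY_{k-1}$ persists for dependent $k>i$ while $\rho_i$ decreases. If $k'>i$, this follows from the third item. If $k'<i$ and some $t_j$ with $j\geq i$ occurs in the leading term of $Y_k$, it follows from the second item, since $Y_{k-1}\leq(2R)^mY_i$. In the remaining case, $Y_k$ has changed by a factor of at most $4$ since the start, while $Y_{k-1}$ has decreased. The path ends in $\mathcal{P}$, which proves the first assertion.

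For real $|u^0_a|<1$ and $1<c_i<2$, consider the curve
\begin{equation}\label{eq;curve}
 \rho_1=e^x,\qquad \rho_i=c_ie^x\quad(i>1\text{ free}),\qquad u=u^0e^{-x}.
\end{equation}
By induction on $i$, the functions $x,Y_1,\ldots,Y_i$ on this curve are the exponents of a chart as in Lemma \ref{lem;one}, and $\cA_i$ restricts into its ring. So a flat element vanishes on each curve. These curves sweep out an open subset of $\mathcal{P}$. We conclude by the first assertion and the identity theorem.
\qed

By taking first nonzero coefficients repeatedly, we can now write any nonzero $f\in\cA_m$, $m\geq1$, as
\[
 f=t^{\gamma}\bigl(c(u)+O(t_1^{\epsilon})\bigr),\qquad 0\neq c\in\R\{u\}.
\]
Restrict this to a curve (\ref{eq;curve}) with generic $u^0$. We see that $f$ is bounded only if $t^{\gamma}$ is bounded, and that a nonzero element of $\cA_{m-1}$ is never $O(t_m^{\epsilon})$. We shall use three consequences.
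\begin{itemize}
\item Expansions are unique. Hence a holomorphic germ which is real at real points, and is approximated by elements of $\cA_m$ to every order in $t_m$, belongs to $\cA_m$.
\item A bounded element has a limit.
\item A bounded element can be written as $f^0+f^+$, where $f^0\in\cA_{m-1}$ is bounded with the same limit, and $f^+=O(t_m^{\epsilon})$.
\end{itemize}

\subsubsection{Substitution}

Let $\cC\times\zeta$ be the chart obtained by adding small coordinates $\zeta$ on which no exponent depends. By Cauchy's estimates, $\cA(\cC\times\zeta)$ is stable under derivatives in $\zeta$. It is also stable under taking coefficients and divided remainders in Taylor's formula at $\zeta=0$.

\begin{lem}\label{lem;subst}
Let $f\in\cA(\cC\times\zeta)$.
\begin{enumerate}
\item If $g$ is a tuple in $\cA(\cC)$ with limit $0$, then $f(g)\in\cA(\cC)$. In particular, normal elements are invertible.
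\item Suppose that $\zeta$ is one variable, that $f\to0$, and that $\del_{\zeta}f$ has a nonzero limit. Then $f(g)=0$ for some $g\in\cA(\cC)$ with limit $0$.
\end{enumerate}
\end{lem}
\pf
Both assertions are classical for $m=0$, and we use induction on $m$. For the first, write $g=g^0+g^+$. Expand each coefficient $f_{\nu}(g^0+g^+)$ by Taylor's formula at $g^0$. This approximates $f(g)$ to every order in $t_m$.

For the second, Rouch\'e's theorem gives a unique small holomorphic solution $g$. By induction, $f^0$ has a small root $g^0\in\cA_{m-1}$, and $g-g^0=O(t_m^{\epsilon})$. Newton's iterates starting from $g^0$ belong to $\cA_m$ by the first assertion. They approximate $g$ to every order.
\qed

\subsection{Refinements}

A \emph{refinement} of $\cC$ is a chart $\cC'$ together with a germ of a real holomorphic map to $\cC$, with the following properties.
\begin{itemize}
\item For each $R$, it sends some $\cB'(R')$ into $\cB(R)$.
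\item It sends the marked sequence to a subsequence of the marked sequence.
\item It pulls $\cA(\cC\times\zeta)$ back into $\cA(\cC'\times\zeta)$.
\item It pulls each $Y_j$ back to a real linear combination of the new exponents plus a bounded element.
\end{itemize}
Normal elements remain normal in a refinement.

Let $\cC_i$ be the chart obtained by forgetting the exponents after $Y_i$. Consider a refinement of $\cC_i$ whose exponents are $o(Y_{i+1})$ along the marked sequence. It extends to a refinement of $\cC$: we append the pull backs of $Y_{i+1},\ldots,Y_m$, the free ones remaining free, and pull back expansions term by term. In particular, we can insert a new exponent at the place given by its size along the sequence.

After passing to a subsequence, any real sequence $\eta$ can be written as
\begin{equation}\label{eq;decomp}
 \eta=\sum_jc_jY_j+\eta' ,
\end{equation}
with every term $O(\eta)$. Here either $\eta'$ converges, or $|\eta'|\to\infty$ and each ratio $|\eta'|/Y_j$ tends to $0$ or $\infty$. To see this, subtract a multiple of $Y_j$ whenever the remainder is comparable to $Y_j$.

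\subsubsection{Normalization}

\begin{prop}\label{prop;normal}
Every $f\in\cA(\cC)$ becomes zero or normal in a refinement. We can choose the refinement so that its dependent exponents are those of $\cC$, up to terms tending to $0$.
\end{prop}
\pf
Attach to each small coordinate $u_a$ a \emph{position} $p_a$ such that $Y_1,\ldots,Y_{p_a}$ do not depend on $u_a$. Initially $p_a=0$. List the small coordinates and the exponents in a single word, with $u_a$ between $Y_{p_a}$ and $Y_{p_a+1}$. Each initial segment of the word is a chart.

\emph{Four operations.} Let $u$ be a small coordinate of position $i$. Each of the following substitutions gives a refinement, by Lemma \ref{lem;subst} and the extension described above.
\begin{description}
\item[(a)] We put $u=g+u'$, where $g\to0$ belongs to the ring of the segment before $u$. Or, if $u\sim c\,t^{\beta}$ along the sequence, with $c\neq0$ and $t^{\beta}$ a monomial in $t_1,\ldots,t_i$, we put $u=t^{\beta}(c+u')$. The positions are unchanged.
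\item[(b)] If $u$ vanishes along the sequence, we put $u=0$.
\item[(c)] Suppose that $\log|u|=o(Y_{i+1})$ along the sequence, or $i=m$. Suppose also that $\eta'$ is unbounded in the decomposition (\ref{eq;decomp}) of $\log|u|$. We insert $Y=|\eta'|$ as a free exponent, and put $u=\pm t^{\beta}e^{\pm Y}$.
\item[(d)] Suppose that $i<m$ and $|u|\leq t_{i+1}^{2\epsilon}$ along the sequence. We replace $Y_{i+1}$ by $Y'=Y_{i+1\,|\,u=0}$, and put $u=e^{-\epsilon Y'}u'$. The new coordinate has position $i+1$, and the other positions are unchanged.
\end{description}
In (d), Lemma \ref{lem;subst} sends $\cA_i$ into the new $\cA_{i+1}$. The difference $Y_{i+1}-Y'$ is $u$ times an element of $\cA_i$, so it tends to $0$ in the new chart. Hence expansions in $t_{i+1}$ give expansions in $e^{-Y'}$, as required.

Order the pairs $\bigl(q,\sum_a(m-p_a)\bigr)$ lexicographically. Operation (a) preserves the pair, and the other operations decrease it. Pass to a chart which minimizes it among all charts reachable by these operations. Then (b), (c) and (d) are not available, even after further operations (a). By (\ref{eq;decomp}), the second form of (a) is therefore always available for every small coordinate.

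Operations (a) are local diffeomorphisms on real points. By Lemma \ref{lem;qa}, they keep nonzero elements nonzero.

\emph{The induction.} Say that $f\in\cA(\cS\times\zeta)$ is \emph{$\zeta$-normal} if $f=t^{\gamma}f_1$, where $f_1$ is bounded and some Taylor coefficient of $f_1$ at $\zeta=0$ has a nonzero limit. Operations (a) preserve this property. We prove the following by induction on the initial segment $\cS$: for any tuple $\zeta$, every nonzero $f\in\cA(\cS\times\zeta)$ becomes $\zeta$-normal after operations (a) on coordinates of $\cS$. The case where $\cS=\cC$ and $\zeta$ is empty is the proposition.

There is nothing to prove for the empty segment. If $\cS$ ends with an exponent $Y_i$, we apply the induction hypothesis to the first nonzero coefficient of the expansion in $t_i$.

Suppose that $\cS=\cS'\times u$. Apply the induction hypothesis to $\cS'$ with the parameters $(u,\zeta)$, and divide by a monomial. Then $f$ is bounded, and the coefficient of some $u^d\zeta^{\mu}$ has a nonzero limit. If $d=0$ we are done. Otherwise we show how to decrease $d$.

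Let $f_{\mu}$ be the coefficient of $\zeta^{\mu}$. We may assume that $d$ is minimal, so that $\del_u^{d-1}f_{\mu}\to0$. By Lemma \ref{lem;subst}, we can shift $u$ so that $\del_u^{d-1}f_{\mu}$ vanishes on $u=0$. Write
\[
 f=\sum_{k<d}a_k(\zeta)\,u^k+a_d(u,\zeta)\,u^d .
\]
The coefficient of $\zeta^{\mu}$ is zero in $a_{d-1}$, and it has a nonzero limit in $a_d$. By the induction hypothesis, we make each nonzero $a_k$, $k<d$, $\zeta$-normal, with monomial $t^{\gamma_k}$. Put $\gamma_d=0$.

Substitute $u=t^{\beta}(c+u')$, and divide by the largest of the monomials $t^{\gamma_k+k\beta}$. The result is bounded. The limits of its Taylor coefficients form a series $\Phi(c+u',\zeta)$, where $\Phi(\xi,\zeta)$ is a nonzero polynomial in $\xi$ of degree at most $d$. The coefficient of $\xi^{d-1}\zeta^{\mu}$ in $\Phi$ is zero. If $\Phi$ has degree $d$, the coefficient of $\xi^d\zeta^{\mu}$ is nonzero. Since $c\neq0$, it follows that $\Phi$ is not divisible by $(\xi-c)^d$. So $d$ has decreased.
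\qed

\subsubsection{Composition with Dulac functions}

We say that $y\in\cA(\cC)$ is \emph{prepared} if it is a real linear combination of dependent exponents plus a bounded element.

\begin{lem}\label{lem;prep}
Finitely many elements of $\cA(\cC)$ can be made prepared by a refinement.
\end{lem}
\pf
The refinements below keep prepared elements prepared, so we treat a single $y$. We use induction on the number of dependent exponents which are $O(y)$ along the sequence. By Proposition \ref{prop;normal}, we may assume that $y$ is normal and tends to $+\infty$.

Let $i$ be the largest index with $Y_i=o(y)$ along the sequence. Since $\log y=o(y)$, the monomial of $y$ involves only $t_1,\ldots,t_i$. Hence $y=y^0+o(1)$ with $y^0\in\cA_i$ normal. If $i=m$, or if $y=o(Y_{i+1})$ along the sequence, we insert $y^0$ as a dependent exponent. Otherwise we may assume that $Y_{i+1}\sim cy$ with $c>0$.

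If $Y_{i+1}$ is dependent, we apply the induction hypothesis to $y-Y_{i+1}/c$.

If $Y_{i+1}$ is free, we use (\ref{eq;decomp}) to write
\[
 Y_{i+1}=cy^0+\sum_{j\leq i}c_jY_j+\eta',\qquad \eta'=o(y^0)\ \text{along the sequence}.
\]
We realize $\eta'$ as a constant plus a new small coordinate, or as plus or minus a new free exponent. We then replace $Y_{i+1}$ by the dependent exponent $y^0$. The displayed formula defines the map to $\cC$. It is a refinement, because $t_{i+1}$ becomes $e^{-cy^0}$ times a normal element involving only earlier exponents.
\qed

\begin{lem}\label{lem;comp}
Let $F$ be a Dulac function on $\Sigma_R$ whose terms $F_k$ are real at real points. Let $x_j\in\cA(\cC)$ be bounded and let $y_j\in\cA(\cC)$ be prepared. Assume that $(x,y)\in\Sigma_R$ along the marked sequence. Then $F(x,y)\in\cA(\cC)$, and the same holds for all partial derivatives of $F$.
\end{lem}
\pf
Suppose that $y_j$ is unbounded, and let $Y_i$ be the last exponent occurring in it. Then $\Re y_j\asymp\Re Y_i$. Since the exponents occurring in $y_j$ belong to $\cA_{i-1}$, we also have $\log|y_j|=o(\Re Y_i)$. By (\ref{eq;dulac}), $F(x,y)$ is a bounded holomorphic germ.

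We use induction on $m$, the case $m=0$ being clear. Let $I$ be the set of those $j$ for which $Y_m$ occurs in $y_j$. Let $y'$ denote the remaining $y_j$. By (\ref{eq;dulac}), the sum of the $F_k$ with $\sum_{j\in I}k_j>N$ is $O(t_m^{cN})$, where $c>0$ does not depend on $N$. The rest of the series is a finite sum
\[
 \sum_{\gamma,\mu}y_I^{\mu}\,e^{-\gamma\cdot y_I}\,F_{\gamma,\mu}(x,y').
\]
Each $F_{\gamma,\mu}$ is the sum of a series in $y'$ as in Definition \ref{df;dulac}, in which only $C_0$ has changed. Indeed, in a finite dimensional space of exponential polynomials, a coefficient is a linear combination of values at finitely many points.

The factors $y_I^{\mu}e^{-\gamma\cdot y_I}$ belong to $\cA(\cC)$, because $y$ is prepared. Write $(x,y')=g^0+g^+$, where $g^+=O(t_m^{\epsilon})$ and the entries of $g^0$ are prepared elements of $\cA_{m-1}$ with the same finite or infinite limits. Only these limits matter in the argument, so by induction $F_{\gamma,\mu}(g^0+\zeta)\in\cA(\cC_{m-1}\times\zeta)$. Substitute $\zeta=g^+$, using Lemma \ref{lem;subst}. This approximates $F(x,y)$ to every order.

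For the derivatives, apply the same argument to $(x,y)+\zeta$ and differentiate in $\zeta$.
\qed

\subsection{The finiteness of nondegenerate zeros}

\begin{thm}\label{thm;omin}
The structure $\RD$ is o-minimal.
\end{thm}
\pf
Let $\mathfrak{F}_n$ be the set of real analytic functions $f$ on $\R^n$ with the following property. For every chart, every $\phi\in\cA(\cC)^n$, and every partial derivative $f'$ of $f$ of order $\geq0$, there is a refinement on whose real points $f'\circ\phi$ agrees with an element of its ring. These sets have the stability properties in Proposition \ref{prop;lion}. For inversion, use Proposition \ref{prop;normal} and Lemma \ref{lem;subst}.

Let $F$ be a Dulac function on $\Sigma_R$. In $\Re F$, substitute
\[
 x_j=14\xi_j/(1+\xi_j^2),\qquad y_j=R+\eta_j^2 .
\]
This maps $\R^{2n}$ onto $\Sigma_R$. By Lemmas \ref{lem;prep} and \ref{lem;comp}, the resulting function lies in $\mathfrak{F}_{2n}$. So it only remains to check the finiteness hypothesis of Proposition \ref{prop;lion}.

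Suppose that $g\in(\mathfrak{F}_n)^n$ has an infinite sequence of distinct nondegenerate zeros. Along a subsequence, each coordinate has the form $c+u_a$ or $1/u_a$, with $u_a\to0$. After normalizing the $u_a$, we obtain a chart and $\phi\in\cA(\cC)^n$ which maps the marked sequence to a subsequence of these zeros.

Refine the chart so that $\det Dg\circ\phi$ and the components of $g\circ\phi$ lie in its ring and are zero or normal. Their values on the marked sequence show that $g\circ\phi=0$ and that $\det Dg\circ\phi$ is normal. Thus $\phi$ maps the real part of some $\cB(R)$ into the set of nondegenerate zeros, which is discrete. By Lemma \ref{lem;qa}, $\phi$ is constant on the real part of $\cB(4R)$. This contradicts the choice of the sequence.
\qed

\section{The end of the proofs}\label{sec;end}

\subsection{Theorems \ref{thm;main} and \ref{thm;local}}

Proposition \ref{prop;quot} gives $H=F/\tau$. The real analytic function $\tau$ is nonzero on a dense subset of $\Sigma_R$, and $H$ is continuous. So the graph of $H$ is the closure of a definable set. This proves Theorem \ref{thm;local}.

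A tame harmonic bundle remains tame when further coordinate hyperplanes are removed. Hence Theorem \ref{thm;local} applies at every point of $X$. Together with Theorem \ref{thm;omin} and \cite[Theorem 1.1]{M1}, it gives Theorem \ref{thm;main}.
\qed

\subsection{Theorem \ref{thm;example}}

Fix a transcendental number $c>0$. Choose $M_0,M_1,M_{\infty}\in SL_2(\C)$ with product $1$ and with traces $2\cosh(4\pi c)$, $0$ and $1$. The eigenvalues of $M_1$ and $M_{\infty}$ have modulus one, and those of $M_0$ do not. So there is no common eigenvector, and the local system is simple.

Let $h$ be its tame pure imaginary harmonic metric, and consider $H(x,y)$ near $0$. We normalize $\det H=1$. Since $M_0$ is semisimple, $H$ is bounded on $\Sigma_R$ by the norm estimate for flat sections (\cite{Si}, \cite[Section 7]{M2}). By (\ref{eq;eigen}), the pairs $(a,\alpha)$ at $0$ are $(0,\pm\ii c)$. At $1$ and $\infty$ we have $\alpha=0$, so the traces of $M_1(\lambda)$ and $M_{\infty}(\lambda)$ do not depend on $\lambda$.

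\subsubsection{The monodromy at the resonances}

For an integer $m\geq1$, define $\rho>0$ by $2c(\rho^{-1}-\rho)=m$. Put
\[
 \lambda=\ii\rho,\qquad \kappa_m=2c(\rho^{-1}+\rho)=\sqrt{m^2+16c^2}.
\]
Both eigenvalues of $M_0(\lambda)$ equal $(-1)^m$. This matrix is not scalar, since the other two traces do not agree up to sign. Thus $N=M_0(\lambda)-(-1)^m$ is a nonzero nilpotent endomorphism, flat for $\nabla^{\lambda}$.

By the same norm estimate, there is a $\nabla^{\lambda}$-flat frame $s_+,s_-$ such that the Gram matrix of $e^{\mp\kappa_my/2}s_{\pm}$ and its inverse are bounded by a power of $y$. The monodromy preserves the line of decaying sections. Hence $Ns_-=0$, and $Ns_+$ is a nonzero multiple of $s_-$. It follows that
\begin{equation}\label{eq;N}
 |N|_h=\exp\bigl(-\kappa_my+O(\log y)\bigr).
\end{equation}

\subsubsection{The exponents of $H$}

Write $H=F/\tau$. By the Phragm\'en--Lindel\"of principle, the asymptotic series of $\tau$ is nonzero. Let $\tau_0(x)$ be the coefficient of its leading term. Away from the zeros of $\tau_0$, division gives an asymptotic expansion
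\[
 H\sim\sum_{\gamma}e^{-\gamma y}H_{\gamma}(x,y),
\]
where $H_{\gamma}$ is rational in $y$. It is locally uniform in complex $x$ and in $\Im y$, so it can be differentiated. Let $\Gamma\subset\R$ be the group generated by those $\gamma$ with $H_{\gamma}\not\equiv0$. We claim that $\kappa_m\in\Gamma$.

The twisted harmonic map has bounded gradient in $(x,y)$. By analytic regularity, $H(\cdot,y)$ extends holomorphically to a strip around the real axis whose width does not depend on $y$. In a $\nabla$-flat frame, the connection form of $\nabla^{\lambda}$ is
\[
 \tfrac12(1-\lambda^{-1})H^{-1}\del H+\tfrac12(1-\lambda)H^{-1}\delbar H .
\]
Its expansion has exponents in $\Gamma$. It has no growing term, because the form is bounded for real $x$.

Fix a generic $x_0\in\,]-4,-3[$. We may compute the parallel transport from $x_0$ to $x_0+2\pi$ along a path in the strip which avoids the zeros of $\tau_0$. Iterated integration then shows that $N(x_0,y)$ has an asymptotic expansion with exponents in $\Gamma$, whose coefficients are meromorphic at $y=\infty$. The claim follows from (\ref{eq;N}).

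Since $c$ is transcendental, the numbers $m^2+16c^2$ are independent modulo squares in $\mathbb{Q}(c)$. So the $\kappa_m$ are linearly independent over $\mathbb{Q}$, and $\Gamma$ is not finitely generated.

On the other hand, a germ at $+\infty$ definable in $\Rae$ is given by a term in restricted analytic functions, $\exp$ and $\log$ \cite{DMM1}. Its transseries is therefore grid-based \cite{Ho}, so its monomials lie in a finitely generated group. An obstruction of this kind was used for the Riemann zeta function in \cite{DMM2}. For generic $x_0$, all the exponents of $H$ occur in $H(x_0,\cdot)$. Hence $H(x_0,\cdot)$ is not definable in $\Rae$.
\qed

\section{An application}\label{sec;app}

Let $(E,\nabla)$ be a semisimple flat bundle on $X-D$. Let $\Psi_h$ be the equivariant map from the universal covering to $GL(r)/U(r)$ given by a tame pure imaginary pluri-harmonic metric. Let $\mathcal{U}$ be a lift of a simply connected semialgebraic open subset of $X-D$.

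\begin{thm}\mbox{}
\begin{itemize}
\item For each $k$, the subset of $X-D$ where $d\Psi_h$ has rank $k$ has the homotopy type of a finite complex.
\item The energy density of $\Psi_h$, with respect to any real analytic hermitian metric on $X$, has finitely many critical values.
\item When $A$ runs through a semialgebraic family of subsets of $GL(r)/U(r)$, the sets $\mathcal{U}\cap\Psi_h^{-1}(A)$ fall into finitely many homeomorphism types.
\end{itemize}
\end{thm}
\pf
Finitely many of the polydiscs in Theorem \ref{thm;local} cover $X$. Cut them along the sets $\arg z_j\in\pi\Z$. This divides $\mathcal{U}$, up to a nowhere dense subset, into finitely many connected definable pieces. On each piece $\Psi_h$ is a constant translate of $H$. By continuity, $\Psi_h$ is definable in $\RD$ on $\mathcal{U}$.

In the same way, the single valued tensor $\operatorname{tr}(H^{-1}dH\,H^{-1}dH)$ is definable on $X-D$. The three assertions now follow from the triangulation theorem, Sard's theorem and the trivialization theorem in o-minimal structures \cite{vdD}.
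\qed

\end{document}
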